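\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmi}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fw}{\mathfrak w}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
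\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Charged rotating black holes in five dimensions]{Existence of charged rotating black holes in five-dimensional Einstein--Maxwell theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the five-dimensional analogues of the Kerr--Newman black holes: stationary, asymptotically flat solutions of the Einstein--Maxwell equations, with no Chern--Simons term or dilaton, which have a smooth non-degenerate spherical horizon. The electric charge, the two angular momenta, and the product of horizon area and surface gravity can be prescribed arbitrarily, without smallness assumptions. The electric and rotational parts of the field are obtained as a harmonic representative of a cohomology class, relative to a positive definite inner product which is itself an unknown. This is a singular harmonic map problem whose target has curvature of both signs. We show that a bound on the magnetic potential defines a convex region of the target, and that a priori estimates and regularity up to the axes hold in this region.
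\end{abstract}

\maketitle

\section{Introduction}
\label{SecIntro}

On a $5$-dimensional spacetime $(M,g)$ of signature $(-,+,+,+,+)$, the Einstein--Maxwell equations for $g$ and a $2$-form $F$ are
\begin{equation}
\label{EqEM}
  \mathrm{Ric}_{\mu\nu}=\tfrac12F_{\mu\alpha}F_\nu{}^\alpha-\tfrac1{12}F_{\alpha\beta}F^{\alpha\beta}g_{\mu\nu},\qquad dF=0,\qquad d{\star F}=0.
\end{equation}
Two families of asymptotically flat black holes with a non-degenerate spherical horizon are known explicitly: the Reissner--Nordstr\"om--Tangherlini solutions, which are charged and static, and the Myers--Perry solutions \cite{MP}, which are neutral and rotating. In four dimensions, the corresponding families are both contained in the Kerr--Newman family. Finding its five-dimensional counterpart is a problem going back to \cite{MP}. No closed form is known, and charged rotating black holes have so far been obtained only numerically or as formal expansions; see \cite{CL} for a recent account. We prove that they exist for all values of the charge and the angular momenta.

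\begin{thmi}
\label{ThmMain}
Let $\ell>0$ and $Q,J_1,J_2\in\R$. Put $X=\{x\in\C^2\colon|x|^2>4\ell\}$ and $\phi^i=\arg x_i$. There is a smooth solution $(g,F=dA)$ of \eqref{EqEM} on $M=\R_t\times X$, invariant under $\pa_t,\pa_{\phi^1},\pa_{\phi^2}$, with the following properties.
\begin{enumerate}
\item It is asymptotically flat: for all $\eps>0$ and $j\geq0$, the $j$-th derivatives of the Cartesian components of $g-(-dt^2+|dx|^2)$ and of $A$ are $\cO(|x|^{-2-j+\eps})$.
\item The level sets of $t$ are Cauchy hypersurfaces. At $|x|^2=4\ell$, the tensors $g$ and $F$ extend smoothly across a bifurcate Killing horizon with bifurcation surface $\mathbb S^3$. Its area $\mathcal A$ and surface gravity $\kappa>0$ satisfy $\kappa\mathcal A=8\pi^2\ell$.
\item The electric charge and the angular momenta are
\[
  \frac1{16\pi}\int_{|x|=R}\star F=Q,\qquad \lim_{R\to\infty}\frac1{16\pi}\int_{|x|=R}\star\,d(\pa_{\phi^i}^\flat)=J_i.
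\]
\item Every constant linear combination $K$ of $\pa_{\phi^1},\pa_{\phi^2}$ satisfies $A(K)^2\leq3g(K,K)$.
\end{enumerate}
\end{thmi}

For a Kerr--Newman black hole one has $\kappa\mathcal A=4\pi\sqrt{m^2-a^2-Q^2}$ in the usual notation, so the range $\ell>0$ corresponds to the full subextremal range. Indeed, every value of $(\kappa\mathcal A,Q,J_1,J_2)$ compatible with a non-degenerate horizon is attained. Property (4) is the a priori bound on which the construction rests. We do not prove uniqueness or continuous dependence on the parameters, and we do not treat the extremal case $\ell=0$.

\subsection{Outline of the argument}
\label{SubsecOutline}

Our formulation resembles the description of stationary Maxwell fields on a fixed background by Hintz and Vasy \cite{HV}. They split a form into a tangential (magnetic) and a normal (electric) part and replace the Lorentzian inner product $|B|^2-|E|^2$ by the Riemannian one, $|B|^2+|E|^2$. The stationary states of finite Riemannian norm are then harmonic representatives of cohomology classes of the spatial slice. For the coupled system, the inner product has to be found together with the representative.

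The orbit space of the symmetry group is a half plane $\ol\Pi$. Its boundary consists of the horizon and of two axes, $\Gamma=\Gamma_1\cup\Gamma_2$. The tangential data are the Gram matrix $G=(g(\pa_{\phi^i},\pa_{\phi^j}))$ and the magnetic potential $\psi=(A(\pa_{\phi^i}))$. The normal data, namely the electric field and the second fundamental form, are encoded in a closed $\R^3$-valued $1$-form $dy$. Its class in $H^1(\ol\Pi,\Gamma;\R^3)\cong\R^3$ is a multiple of $(Q,J_1,J_2)$. The field equations require $dy$ to be coclosed relative to a positive definite matrix $W=W(G,\psi)$; altogether, they say that $\Phi=(G,\psi,y)$ is an axisymmetric harmonic map from $\R^3\setminus\Gamma$ to an $8$-dimensional Riemannian manifold $\cT$. Theorem~\ref{ThmMain} follows from a non-linear version of the existence part of the Hodge theorem:

\begin{thmi}
\label{ThmHodge}
For each $\ell>0$, every class in $H^1(\ol\Pi,\Gamma;\R^3)$ is represented by $dy$ for an axisymmetric harmonic map $\Phi=(G,\psi,y)\colon\R^3\setminus\Gamma\to\cT$ which is regular at $\Gamma$, is asymptotic to the Schwarzschild--Tangherlini map, and satisfies $\sup G^{ij}\psi_i\psi_j<3$.
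\end{thmi}

The precise version is Theorem~\ref{ThmSummary}. The difficulty is that $\cT$ has planes of positive sectional curvature, so that the distance between two harmonic maps need not be subharmonic. The positive curvature comes from the Lorentzian invariant $|B|^2-|E|^2$ in \eqref{EqEM}. Our main observation is that this invariant enters the Bochner formula for $|\psi|^2=G^{ij}\psi_i\psi_j$ in a special way:
\begin{equation}
\label{EqIntroKey}
  \Delta|\psi|^2=(\text{sum of squares})+\bigl(1-\tfrac13|\psi|^2\bigr)\bigl(|B|^2-|E|^2\bigr).
\end{equation}
The last term has the wrong sign for electric fields when $|\psi|^2<3$, and for magnetic fields when $|\psi|^2>3$. It vanishes when $|\psi|^2=3$, so the region $\cU=\{|\psi|^2<3\}$ has convex boundary. A second identity shows that $|y|_W^2$ is convex on all of $\cT$, with a Laplacian controlling $|E|^2$. Adding it to $-\log(1-\frac13|\psi|^2)$ reverses the sign of the electric term, and we obtain a function whose Laplacian controls the Riemannian norm of the field. This function replaces the distance, both in the a priori estimates and in the regularity theory.

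\subsection{Earlier and related results}
\label{SubsecPrevious}

Charged rotating black holes for \eqref{EqEM} were computed numerically by Kunz, Navarro-L\'erida and Petersen \cite{KNP}. Expansions in the charge or in the angular momenta were given by Aliev and Frolov \cite{AF}, Aliev \cite{Al}, Navarro-L\'erida \cite{NL}, and Deshpande and Lunin \cite{DL}. Colling and Liu \cite{CL} recently constructed charged rotating near-horizon geometries. If one adds the Chern--Simons term of minimal supergravity, explicit black holes exist \cite{CCLP}, but they do not solve \eqref{EqEM} unless $F\wedge F=0$. We know of no earlier existence proof for the solutions in Theorem~\ref{ThmMain} with $Q\neq0$ and $(J_1,J_2)\neq0$, even for small parameters.

The reduction to a harmonic map by means of twist potentials is classical; for higher-dimensional Einstein--Maxwell theory, see Ida and Uchida \cite{IU}. Hollands and Yazadjiev \cite{HY} proved uniqueness under additional restrictions on the fields which reduce the target to a symmetric space. The construction of black holes from singular harmonic maps, using a model map and an exhaustion, is due to Weinstein \cite{W1,W2}. It was carried out in five dimensions by Khuri, Weinstein and Yamada \cite{KWY} in vacuum, and by Alaee, Khuri and Kunduri \cite{AKK} in minimal supergravity. In all these works the target is a symmetric space of non-positive curvature.

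Convex regions in targets with positive curvature were used by Hildebrandt, Kaul and Widman \cite{HKW}. In Lemma~\ref{LemmaMorrey} we adapt two devices from that theory, hole filling against a Green's function and a finite iteration through a family of convex functions; see \cite{HJW,JXY}. Regularity at the axis in four spacetime dimensions is due to Weinstein \cite{W1}, Li and Tian \cite{LT} and Nguyen \cite{Ng}, and the bootstrap in Section~\ref{SubsecSmooth} is of the same kind.

\subsection{Plan of the paper}

Section~\ref{SecSetup} describes the harmonic map problem. In Section~\ref{SecHarmonic} we establish the convexity properties and the regularity theory, and prove Theorem~\ref{ThmHodge}. In Section~\ref{SecSpacetime} we reconstruct the spacetime and prove Theorem~\ref{ThmMain}.

\section{Analytic setup}
\label{SecSetup}

\subsection{The harmonic map equations}

Let $\cT$ be the set of triples $(G,\psi,y)$, where $G$ is a positive definite symmetric $2\times2$ matrix, $\psi\in\R^2$, and $y=(\chi,\zeta)\in\R\times\R^2$. For a positive definite matrix $S$ we write $|v|_S^2=v^\top Sv$. Norms and inner products of $\R^2$-valued objects without subscript refer to $S=G^{-1}$. Put
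\[
  s=\tfrac12\log\det G,\quad \Theta=d\zeta-\psi\,d\chi,\quad B=d\psi,\quad E=e^{-s}d\chi,\quad T=e^{-s}\Theta,
\]
and define the $3\times3$ matrix $W$ by
\[
  |(v_0,v')|_W^2=e^{-2s}\bigl(v_0^2+|v'-v_0\psi|^2\bigr),\qquad (v_0,v')\in\R\times\R^2.
\]
Thus $|dy|_W^2=|E|^2+|T|^2$. We give $\cT$ the Riemannian metric
\[
  h=ds^2+\tfrac14\tr\bigl((G^{-1}dG)^2\bigr)+\tfrac12\bigl(|B|^2+|E|^2+|T|^2\bigr).
\]
For a map $\Phi$ from a Euclidean domain to $\cT$, we regard $B,E,T$ as $1$-forms on the domain, denote contraction of the domain indices by a dot, and put
\[
  \fm=|B|^2+|E|^2+|T|^2.
\]
Our Laplacian is $\Delta=\dv\nabla$. Varying $y$, $\psi$ and $G$ gives the harmonic map equations
\begin{align}
\label{EqHy} \dv(W\nabla y)&=0,\\
\label{EqHpsi} \dv(G^{-1}\nabla\psi)&=-G^{-1}T\cdot E,\\
\label{EqHG} \dv(G^{-1}\nabla G)&=-G^{-1}(B\cdot B^\top+T\cdot T^\top)+\tfrac13(|B|^2-|E|^2)I.
\end{align}
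The trace of \eqref{EqHG} is
\begin{equation}
\label{EqHs}
  -2\Delta s=\tfrac13|B|^2+\tfrac23|E|^2+|T|^2.
\end{equation}

We identify axisymmetric functions on $\R^3$ with functions of the cylindrical coordinates $(\rho,z)$. Let $\Pi=\{\rho>0\}$, and let $*$ be the Hodge star of $d\rho^2+dz^2$, so that $d(\rho\,{*\theta})=\rho(\dv\theta)\,d\rho\wedge dz$ for $1$-forms $\theta$. We use the standard reduction (cf.\ \cite{IU,HY}) in the following form.

\begin{lemma}
\label{LemmaReduction}
Let $\Phi$ be an axisymmetric harmonic map on $\{\rho>0\}$. There are functions $V,\omega^1,\omega^2,\nu$ on $\Pi$, unique up to additive constants, with
\begin{gather}
\label{EqConj} d(V,\omega)=\rho\,{*W}dy,\\
\label{EqNu} 2\pa_\rho\nu=\rho\bigl(|\pa_\rho\Phi|_h^2-|\pa_z\Phi|_h^2\bigr),\qquad\pa_z\nu=\rho\,h(\pa_\rho\Phi,\pa_z\Phi).
\end{gather}
With $\varpi^i=d\phi^i+\omega^i\,dt$, a solution of \eqref{EqEM} is given by
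\begin{equation}
\label{EqAnsatz}
  g=e^{-2s}\bigl(-\rho^2dt^2+e^{2\nu}(d\rho^2+dz^2)\bigr)+G_{ij}\varpi^i\varpi^j,\qquad A=V\,dt+\psi_i\varpi^i.
\end{equation}
\end{lemma}
\begin{proof}
The integrability condition for \eqref{EqConj} is \eqref{EqHy}. The one for \eqref{EqNu} holds because the stress tensor of a harmonic map is divergence free. Note that \eqref{EqConj} is equivalent to
\begin{equation}
\label{EqConj2}
  dV+\psi_i\,d\omega^i=\rho e^{-2s}\,{*d\chi},\qquad G\,d\omega=\rho e^{-2s}\,{*\Theta}.
\end{equation}
Let $\mathbf G$ and $\mathbf A$ be the components of $g$ and $A$ along the three Killing fields, so $\det\mathbf G=-\rho^2$. Maxwell's equations and the corresponding components of Einstein's equations are
\[
  \dv(\mathbf G^{-1}\nabla\mathbf A)=0,\qquad\dv(\mathbf G^{-1}\nabla\mathbf G)=-\mathbf G^{-1}\nabla\mathbf A\cdot\nabla\mathbf A^\top+\tfrac13(|B|^2-|E|^2)I.
\]
By \eqref{EqConj2},
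\begin{align*}
  (\mathbf G^{-1}d\mathbf A)^t&=-\rho^{-1}{*d\chi},& (\mathbf G^{-1}d\mathbf A)^i&=(G^{-1}d\psi)^i+\rho^{-1}\omega^i\,{*d\chi},\\
  (\mathbf G^{-1}d\mathbf G)^t{}_j&=-\rho^{-1}{*\Theta_j},& (\mathbf G^{-1}d\mathbf G)^i{}_j&=(G^{-1}dG)^i{}_j+\rho^{-1}\omega^i\,{*\Theta_j}.
\end{align*}
The equations for the components on the left hold identically, and those for the components on the right become \eqref{EqHpsi} and \eqref{EqHG}. The other entries follow from the trace and from symmetry. The trace-free part of Einstein's equations along $\Pi$ is \eqref{EqNu}, its trace follows from the Bianchi identity, and the mixed components vanish identically.
\end{proof}

\subsection{The model map and coordinates near the axes}

Fix $\ell>0$ and $\mathbf c\in\R^3$. Let $\Gamma_1=\{\rho=0,\ z\geq\ell\}$, $\Gamma_2=\{\rho=0,\ z\leq-\ell\}$ and $r=(\rho^2+z^2)^{1/2}$, and put
\[
  \mu_1=\sqrt{\rho^2+(z-\ell)^2}-(z-\ell),\qquad\mu_2=\sqrt{\rho^2+(z+\ell)^2}+(z+\ell).
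\]
The function $\log\mu_i$ is smooth and harmonic on $\R^3\setminus\Gamma_i$. With $G_0=\diag(\mu_1,\mu_2)$, the harmonic map $(G_0,0,0)$ gives the Schwarzschild--Tangherlini metric $g_0$, whose standard coordinates are $x_i=\sqrt{\mu_i}\,e^{i\phi^i}$. These identify $\ol\Pi$ with the quotient of $\ol X=\{|x|^2\geq4\ell\}$ by the torus, and
\begin{equation}
\label{EqAlpha}
  \alpha^2:=\frac{\rho^2}{\mu_1\mu_2}=1-\frac{4\ell}{|x|^2}.
\end{equation}
Quantities associated with $g_0$ carry the subscript $0$.

Choose a smooth axisymmetric function $y_0\colon\R^3\to\R^3$ which equals $0$ near $\Gamma_1$, equals $\mathbf c$ near $\Gamma_2$, and is homogeneous of degree $0$ for large $r$. Then $dy_0$ represents the class $\mathbf c\in H^1(\ol\Pi,\Gamma;\R^3)$. Our model map is $\Phi_0=(G_0,0,y_0)$. Since $W_0=(\mu_1\mu_2)^{-1}\diag(1,\mu_1^{-1},\mu_2^{-1})$, and $\mu_i\gtrsim\la r\ra$ on the support of $\nabla y_0$, we have
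\begin{equation}
\label{EqModel}
  |\nabla y_0|_{W_0}\leq C\la r\ra^{-2},\qquad|\Delta y_0|_{W_0}\leq C\la r\ra^{-3}.
\end{equation}

We now introduce coordinates adapted to $\Gamma_1$. For $\Gamma_2$, one exchanges the indices $1,2$, reflects $z$, and applies the isometry $y\mapsto y-\mathbf c$. On the domain, define $\xi,\eta\geq0$ by
\[
  \rho=\xi\eta,\qquad z-\ell=\tfrac12(\xi^2-\eta^2).
\]
Then $\mu_1=\eta^2$ and $\Gamma_1=\{\eta=0\}$, and the horizon lies in $\{\xi=0\}$. We view $\xi=|x'|$ and $\eta=|x''|$ as functions on $\R^4=\R^2_{x'}\times\R^2_{x''}$. On functions of $(\xi,\eta)$, the Laplacian and the products of gradients on $\R^4$ are $\xi^2+\eta^2$ times those on $\R^3$. An axisymmetric harmonic map therefore lifts to a harmonic map on a subset of $\R^4$, where the endpoint of $\Gamma_1$ is no different from its other points. By \eqref{EqAlpha}, smooth functions of $(\xi^2,\eta^2)$ are the same as smooth torus-invariant functions on $\ol X\cap\{x_2\neq0\}$.

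On the target, write
\[
  G=e^{2a}(d\phi^2+w\,d\phi^1)^2+e^{2b}(d\phi^1)^2,\qquad\sigma=\zeta-\chi\psi.
\]
Together with $\psi$ and $\chi$, this gives global coordinates on $\cT$. We have $s=a+b$ and
\begin{equation}
\label{EqIwasawa}
  h=2\,da^2+2\,da\,db+2\,db^2+\tfrac12\sum_nc_n\theta_n^2,
\end{equation}
where $n$ runs over the six coordinates in the following table.
\[
\begin{array}{c|l|l|c}
 n&\theta_n&c_n&\text{weight }k_n\\ \hline
 \psi_2&d\psi_2&e^{-2a}&0\\
 w&dw&e^{2a-2b}&1\\
 \psi_1&d\psi_1-w\,d\psi_2&e^{-2b}&1\\
 \chi&d\chi&e^{-2a-2b}&1\\
 \sigma_2&d\sigma_2+\chi\,d\psi_2&e^{-4a-2b}&1\\
 \sigma_1&d\sigma_1+\chi\,d\psi_1-w\,\theta_{\sigma_2}&e^{-2a-4b}&2
\end{array}
\]
The maps $\iota_\lambda\colon(a,b,n)\mapsto(a,b+\log\lambda,\lambda^{k_n}n)$ are isometries which preserve $|\psi|$ and $|y|_W$. For a harmonic map, $\Delta a$ and $\Delta b$ are constant linear combinations of the $c_n|\theta_n|^2$. The remaining equations, in terms of $j_n=c_n\theta_n$, are
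\begin{equation}
\label{EqSystem}
\begin{aligned}
 \dv j_{\sigma_1}&=0,& \dv j_\chi&=j_{\sigma_1}\cdot\theta_{\psi_1}+j_{\sigma_2}\cdot\theta_{\psi_2},\\
 \dv j_{\sigma_2}&=j_{\sigma_1}\cdot\theta_w,& \dv j_{\psi_2}&=j_{\psi_1}\cdot\theta_w-j_{\sigma_2}\cdot\theta_\chi,\\
 \dv j_{\psi_1}&=-j_{\sigma_1}\cdot\theta_\chi,\qquad& \dv j_w&=-j_{\psi_1}\cdot\theta_{\psi_2}-j_{\sigma_1}\cdot\theta_{\sigma_2}.
\end{aligned}
\end{equation}

\begin{definition}
\label{DefRegular}
Put $\tilde b=b-\log\eta$ and $v_n=\eta^{-2k_n}n$. We call $\Phi$ \emph{regular at $\Gamma_1$} if $a$, $\tilde b$ and all $v_n$ are smooth functions of $(\xi^2,\eta^2)$ near $\Gamma_1$. Regularity at $\Gamma_2$ is defined in the same way.
\end{definition}

\begin{rmk}
The surface $\{G=I,\ y=0\}\subset\cT$ is flat. Its second fundamental form can be read off from \eqref{EqIwasawa}, and the Gauss equation shows that the sectional curvature of $\cT$ along it is $\frac13+\frac12=\frac56$. So the existence theory used in \cite{W2,KWY,AKK} does not apply.
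\end{rmk}

\section{Harmonic representatives}
\label{SecHarmonic}

\subsection{Convex functions on the target}
\label{SubsecConvex}

For a positive definite matrix function $S$, put
\[
  \cR_S(v)=v^\top S\dv(S^{-1}\nabla S)\,v.
\]
Expanding both sides shows that every vector-valued function $v$ satisfies
\begin{equation}
\label{EqBochner}
  \Delta|v|_S^2=|\nabla v|_S^2+|\nabla(Sv)|_{S^{-1}}^2+2v^\top\dv(S\nabla v)+\cR_S(v).
\end{equation}
Since $\nabla|v|_S^2=v^\top S\nabla v+v^\top\nabla(Sv)$, the first two terms on the right add up to at least $2\bigl|\nabla|v|_S\bigr|^2$. This gives the Kato inequality
\begin{equation}
\label{EqKato}
  \Delta|v|_S\geq-|\dv(S\nabla v)|_{S^{-1}}-f|v|_S\qquad\text{if }\cR_S\geq-2fS,\ f\geq0,
\end{equation}
in the sense of distributions. Define
\[
  q=1-\tfrac13|\psi|^2,\qquad\cU=\{q>0\}\subset\cT.
\]

\begin{prop}
\label{PropConvex}
Let $\Phi$ be a harmonic map from a Euclidean domain of any dimension to $\cT$.
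\begin{enumerate}
\item For every constant $c\in\R^2$,
\begin{equation}
\label{EqKey}
  \Delta|\psi-c|^2\geq\bigl(1-\tfrac13|\psi-c|^2\bigr)\bigl(|B|^2-|E|^2\bigr).
\end{equation}
\item We have $\cR_W\geq0$, and $\log|v|_W^2$ is subharmonic for every constant $v\in\R^3\setminus0$.
\item For every smooth $\R^3$-valued function $y_1$,
\begin{equation}
\label{EqY}
  \Delta|y-y_1|_W^2\geq|E|^2+|T|^2-2|\nabla y_1|_W^2-2|y-y_1|_W|\Delta y_1|_W.
\end{equation}
\item Let $c$ and $y_1$ be constant. Wherever $|\psi-c|^2<3$,
\begin{equation}
\label{EqBarrier}
  \Delta\Bigl(-\log\bigl(1-\tfrac13|\psi-c|^2\bigr)+|y-y_1|_W^2\Bigr)\geq-2\Delta s\geq\tfrac13\fm.
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
Transposing \eqref{EqHG} gives, for $u\in\R^2$,
\begin{equation}
\label{EqRG}
  \cR_{G^{-1}}(u)=|\la u,B\ra|^2+|\la u,T\ra|^2-\tfrac13|u|^2\bigl(|B|^2-|E|^2\bigr).
\end{equation}
Let $v=(v_0,c)$ be constant and put $u=c-v_0\psi$. Then $\nabla u=-v_0B$, and \eqref{EqHpsi} gives $u^\top\dv(G^{-1}\nabla u)=v_0E\cdot\la u,T\ra$. We insert this into \eqref{EqBochner} and complete a square:
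\begin{equation}
\label{EqU}
\begin{split}
  \Delta|u|^2={}&|\nabla(G^{-1}u)|_G^2+|\la u,B\ra|^2+|v_0E+\la u,T\ra|^2\\
  &+\bigl(v_0^2-\tfrac13|u|^2\bigr)\bigl(|B|^2-|E|^2\bigr).
\end{split}
\end{equation}
For $v_0=1$, this proves (1) and \eqref{EqIntroKey}.

For (2), let $S=e^{2s}W$. Then $|v|_S^2=v_0^2+|u|^2$ and $Sv=(v_0-\psi^\top G^{-1}u,\,G^{-1}u)$. The dual norm is $|(p_0,p')|_{S^{-1}}^2=(p_0+\psi^\top p')^2+|p'|_G^2$, so
\[
  |\nabla(Sv)|_{S^{-1}}^2=|\la u,B\ra|^2+|\nabla(G^{-1}u)|_G^2.
\]
Comparing \eqref{EqBochner} for the constant vector $v$ with \eqref{EqU}, we see that $\cR_S(v)$ is the sum of the last two terms of \eqref{EqU}. Now $e^{2s}\cR_W(v)=\cR_S(v)-2(\Delta s)|v|_S^2$, so \eqref{EqHs} yields
\[
  e^{2s}\cR_W(v)=|v_0E+\la u,T\ra|^2+|u|^2\bigl(|E|^2+|T|^2\bigr)+v_0^2\bigl(\tfrac43|B|^2-\tfrac13|E|^2+|T|^2\bigr).
\]
This is non-negative, because $|v_0E+\la u,T\ra|^2+|u|^2|T|^2\geq\frac12v_0^2|E|^2$. Consequently
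\[
  \Delta|v|_W^2\geq|\nabla(Wv)|_{W^{-1}}^2\geq\bigl|\nabla|v|_W^2\bigr|^2/|v|_W^2,
\]
which finishes the proof of (2).

For (3), let $v=y-y_1$ and $P=W^{-1}\nabla(Wv)$. By \eqref{EqHy},
\[
  v^\top\dv(W\nabla v)=-\la v,\Delta y_1\ra_W-\la P-\nabla v,\nabla y_1\ra_W.
\]
Hence \eqref{EqBochner} becomes
\[
  \Delta|v|_W^2=|\nabla y|_W^2+|P-\nabla y_1|_W^2-2|\nabla y_1|_W^2-2\la v,\Delta y_1\ra_W+\cR_W(v),
\]
and (3) follows from (2). Finally, (1) implies
\begin{equation}
\label{EqLog}
  -\Delta\log\bigl(1-\tfrac13|\psi-c|^2\bigr)\geq\tfrac13\bigl(|B|^2-|E|^2\bigr).
\end{equation}
Adding \eqref{EqY} and comparing with \eqref{EqHs} gives (4).
\end{proof}

Applied to geodesics, the inequalities with constant parameters are lower bounds for Hessians of functions on $\cT$. They therefore also hold, in the sense of distributions, for weakly harmonic maps with values in a compact subset of the domain of the function in question.

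\begin{cor}
\label{CorExhaustion}
The function $\cC=2s-\log q+|y|_W^2+\tr W$ is convex on $\cU$, and its sublevel sets are compact subsets of $\cU$.
\end{cor}
\begin{proof}
Convexity follows from parts (2) and (4). Since $\tr W\geq e^{-2s}(1+\tr G^{-1})$, an upper bound for $\cC$ bounds $|s|$ and $\tr G^{-1}$, and so confines $G$ to a compact set. It then bounds $q$ from below and $|y|$ from above.
\end{proof}

\subsection{Decay of the energy}
\label{SubsecMorrey}

We treat interior points and points of the axis together. Let $\B_R\subset\R^N$ denote concentric balls, and let $d$ be the distance to their center. We consider two situations.
\begin{enumerate}
\item[(I)] $N\in\{3,4\}$, and $\Phi\in H^1(\B_1)$ is weakly harmonic. Here we set $\eta\equiv1$.
\item[(II)] $N=4$, the center lies in $\{\eta=0\}$, and $\Phi$ is a smooth harmonic map on $\B_1\cap\{\eta>0\}$ which is invariant under rotations of $x''$.
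\end{enumerate}
Let $\wt\Phi=\iota_{1/\eta}\Phi$; its coordinates are $a$, $\tilde b$ and $\eta^{-k_n}n$. We assume that
\begin{equation}
\label{EqK}
  \text{the coordinates of $\wt\Phi$ are bounded by $K$,}\qquad q\geq1/K.
\end{equation}
Balls of other radii are reduced to this setting by a dilation, combined in case (II) with $\iota_\lambda$. Put
\[
  \fw=e^{2a-2b}|\nabla w|^2,\qquad\fe=|\nabla a|^2+|\nabla\tilde b|^2+\fw+\fm.
\]
The forms $\theta_n$ are triangular in the $dn$, so \eqref{EqK} implies that $\fe$ is comparable to $|\nabla a|^2+|\nabla\tilde b|^2+\sum_n\eta^{-2k_n}|\nabla n|^2$.

\begin{lemma}
\label{LemmaMorrey}
There are $C,\delta>0$, depending only on $K$, such that $\int_{\B_R}\fe\leq CR^{N-2+2\delta}$ for $R\leq\frac12$.
\end{lemma}
\begin{proof}
Call $p\in\cT$ \emph{admissible} if its coordinates are bounded by $K$ and if, in case (II), those of positive weight vanish. For admissible $p$ and $t\in\R$, the functions $|\psi-t\psi_p|^2$, $|y-y_p|_W^2$ and $e^{2a-2b}(w-w_p)^2$ take the same values at $\Phi$ and at $\wt\Phi$. By \eqref{EqIwasawa} and \eqref{EqSystem},
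\[
  |\Delta a|+|\Delta\tilde b|\leq C(\fw+\fm),\qquad\Delta(a-b)\geq\fw-C\fm,\qquad|\dv j_w|\leq Ce^{a-b}\fm.
\]
Using \eqref{EqBochner} with $S=e^{2a-2b}$, we get $\Delta\bigl(e^{2a-2b}(w-w_p)^2\bigr)\geq\fw-C\fm$. So for a sufficiently large constant $K_1$,
\begin{equation}
\label{EqDp}
\begin{gathered}
  D_p:=(a-a_p)^2+(\tilde b-b_p)^2+K_1e^{2a-2b}(w-w_p)^2\\
  \text{satisfies}\quad\Delta D_p\geq\fe-C\fm.
\end{gathered}
\end{equation}
In case (II), the set $\{\eta=0\}$ has codimension $2$ and is therefore polar. Bounded subharmonic functions on its complement extend subharmonically, so the lower bounds on Laplacians in Steps (1)--(3) below hold across it.

\textit{Step (1): a ball with small energy.} By \eqref{EqBarrier} and \eqref{EqDp}, the bounded function $D_p+K_2(-\log q+|y|_W^2)$ has Laplacian at least $\fe$ when $K_2$ is large. Testing against a cutoff of $d^{2-N}$ gives
\[
  I(\tfrac12)\leq C,\qquad\text{where }I(R):=\int_{\B_R}d^{2-N}\fe.
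\]
Thus $\int_0^{1/2}\bigl(R^{2-N}\int_{\B_R}\fe\bigr)\,dR/R\leq C$. For every $\eps>0$ there is therefore a radius $R_1\leq\frac12$, bounded from below in terms of $\eps$ and $K$, with $R_1^{2-N}\int_{\B_{R_1}}\fe\leq\eps^2$.

Let $\Omega$ be $\B_R$ or $\B_R\setminus\B_{R/2}$. Let $p(\Omega)$ be the admissible point whose unconstrained coordinates are the averages over $\Omega$ of those of $\wt\Phi$. Then, with distances measured in coordinates,
\begin{equation}
\label{EqPoincare}
  \int_\Omega|\wt\Phi-p(\Omega)|^2\leq CR^2\int_\Omega\fe.
\end{equation}
For the averaged coordinates this is Poincar\'e's inequality. For a coordinate $n$ of weight $k>0$ in case (II), write $\eta=d\sin\gamma$, $0\leq\gamma\leq\pi/2$. The measure on spheres about the center contains the factor $\sin\gamma\cos\gamma\,d\gamma$. Since $n$ vanishes at $\gamma=0$, Cauchy--Schwarz gives
\[
  \frac{n(\gamma)^2}{\sin^{2k}\gamma}\leq C(1+|\log\cos\gamma|)\int_0^{\pi/2}\frac{|\pa_\gamma n(\gamma')|^2}{\sin^{2k}\gamma'}\sin\gamma'\cos\gamma'\,d\gamma',
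\]
and integration over $\Omega$ proves \eqref{EqPoincare}.

\textit{Step (2): small oscillation of $\psi$.} Let $p=p(\B_{R_1})$. By \eqref{EqPoincare}, the average of $|\wt\Phi-p|$ over $\B_{R_1}$ is at most $C\eps$. In particular, $q(p)\geq\delta_0:=1/(2K)$ when $\eps$ is small. For $t\in[0,1]$, put
\[
  q_t=1-\tfrac13|\psi-t\psi_p|^2.
\]
Then $q_t(p)\geq q(p)\geq\delta_0$. Fix an integer $L=L(K)$ with $|\pa_tq_t|\leq L\delta_0/4$ on $\B_1$. We claim that $q_{j/L}\geq\delta_0/4$ on $\B_{2^{-j}R_1}$ for $0\leq j\leq L$.

This holds for $j=0$. Suppose it holds for $j$, and let $t=j/L$. By \eqref{EqBarrier}, the function $-\log q_t+|y-y_p|_W^2$ is subharmonic on $\B_{2^{-j}R_1}$. It differs there from the constant $-\log q_t(p)$ by at most $C|\wt\Phi-p|$. The mean value inequality gives
\begin{equation}
\label{EqSlide}
  -\log q_t\leq-\log q_t(p)+C\eps\quad\text{on }\B_{2^{-j-1}R_1},
\end{equation}
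with $C=C(K)$. For small $\eps$, this implies $q_t\geq\delta_0/2$ on that ball, and hence the claim for $j+1$ if $j<L$. For $j=L$ we have $q_1(p)=1$, and \eqref{EqSlide} shows that $|\psi-\psi_p|^2\leq C\eps$ on $\B_{R_2}$, where $R_2=2^{-L-1}R_1$.

\textit{Step (3): hole filling.} Let $R\leq R_2$, and now take $p=p(\B_R\setminus\B_{R/2})$. By Step (2), we can fix $\eps=\eps(K)$ so that $|\psi-\psi_p|\leq1$ on $\B_R$. Then \eqref{EqKey} gives $\Delta|\psi-\psi_p|^2\geq\frac23|B|^2-|E|^2$. For large $K_3$, the function
\[
  D=D_p+K_3\bigl(|\psi-\psi_p|^2+2|y-y_p|_W^2\bigr)
\]
therefore satisfies $\Delta D\geq\fe$ and $0\leq D\leq C|\wt\Phi-p|^2$ on $\B_R$. We test against $d^{2-N}$ times a cutoff which is supported in $\B_R$ and equals $1$ on $\B_{R/2}$. The contribution of the pole has a favorable sign, since $D\geq0$. Using \eqref{EqPoincare}, we obtain
\[
  I(R/2)\leq CR^{-N}\int_{\B_R\setminus\B_{R/2}}D\leq C\bigl(I(R)-I(R/2)\bigr).
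\]
So $I(R/2)\leq\frac C{C+1}I(R)$, and iteration proves the lemma.
\end{proof}

\begin{cor}
\label{CorInterior}
In case \textup{(I)}, $\Phi$ is smooth, and each of its derivatives is bounded on $\B_{1/2}$ in terms of $K$. In case \textup{(II)}, $\fe\leq C\eta^{2\delta-2}$ on $\B_{1/2}$, for some $C,\delta>0$ depending only on $K$.
\end{cor}
\begin{proof}
In case (I), the lemma applies around every point, and Morrey's lemma gives a H\"older estimate. H\"older continuous weakly harmonic maps are smooth, with interior estimates in terms of the H\"older norm \cite[Chapter~8]{LU}.

In case (II), consider a point at a small distance $R$ from the axis. Dilate the ball of radius $R/2$ around it to unit size, and compose $\Phi$ with $\iota_{1/R}$. By case (I), $R^2\fe$ is uniformly Lipschitz near the center of the dilated ball. By the lemma, applied at the nearest point of the axis, its integral is $\cO(R^{2\delta})$. Hence its value at the center is $\cO(R^{2\delta/5})$.
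\end{proof}

\subsection{Smoothness at the axes}
\label{SubsecSmooth}

\begin{prop}
\label{PropSmooth}
In case \textup{(II)}, assuming \eqref{EqK}, the functions $a,\tilde b,v_n$ are smooth on $\B_{1/4}$. Each of their derivatives is bounded in terms of $K$.
\end{prop}
\begin{proof}
We shrink the ball at each step without comment. Write $u$ for any of $a,\tilde b,\psi_2$, write $v$ for any $v_n$ of weight one, and put $\bar v=v_{\sigma_1}$. Let $\vartheta_n=\eta^{-2}\theta_n$ for $n$ of weight one, and let $\tau=\eta^{-4}\theta_{\sigma_1}$. Then
\begin{equation}
\label{EqForms}
\begin{split}
  \vartheta_n&=\nabla v_n+2v_n\nabla\log\eta+v_n'\nabla\psi_2,\qquad v_n'\in\{0,-v_w,v_\chi\},\\
  \tau&=\nabla\bar v+4\bar v\nabla\log\eta+v_\chi\vartheta_{\psi_1}-v_w\vartheta_{\sigma_2}+v_\chi v_w\nabla\psi_2.
\end{split}
\end{equation}
The harmonic map equations take the form
\begin{equation}
\label{EqSchematic}
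\begin{gathered}
  \Delta u\simeq\nabla u\cdot\nabla u+\eta^2\vartheta\cdot\vartheta+\eta^4|\tau|^2,\qquad\dv\vartheta\simeq\nabla u\cdot\vartheta+\eta^2\tau\cdot\vartheta,\\
  \dv\tau=\nabla(2a+4\tilde b)\cdot\tau.
\end{gathered}
\end{equation}
Here $\simeq$ denotes a sum of terms of the indicated types, with coefficients which are smooth functions of the $u$. For a function $f$ of $(x',\eta)$,
\[
  \Delta_kf:=\dv(\nabla f+2kf\nabla\log\eta)=\Delta f+2k\eta^{-1}\pa_\eta f
\]
is the Laplacian of $f$ on $\R^2\times\R^{2+2k}$. Taking divergences in \eqref{EqForms} and using \eqref{EqSchematic}, we thus obtain Poisson equations for $u$, $v$ and $\bar v$, with $k=0,1,2$ respectively.

\textit{Step (1): almost optimal decay.} For $0<\delta<1$, consider the estimates
\begin{equation}
\label{EqHdelta}
  |\nabla u|\lesssim\eta^{\delta-1},\qquad|v|+\eta|\nabla v|\lesssim\eta^{\delta-1},\qquad|\bar v|+\eta|\nabla\bar v|\lesssim\eta^{\delta-2}.
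\end{equation}
They hold for some $\delta$ by Corollary~\ref{CorInterior}, since the coordinates of positive weight vanish at $\eta=0$. They imply $|\vartheta|\lesssim\eta^{\delta-2}$ and $|\tau|\lesssim\eta^{\delta-3}$. By \eqref{EqForms} and \eqref{EqSchematic}, each unknown $f$ of weight $k$ then satisfies
\[
  |\Delta_kf|\lesssim\eta^{2\delta-2-k}.
\]
The right side is locally integrable on $\R^2\times\R^{2+2k}$. The flux of $\nabla f$ through a cylinder of radius $\eta$ is $\cO(\eta^{k+\delta})$, so the equation holds across $\eta=0$. Estimating the gradient of the Newtonian potential gives
\begin{equation}
\label{EqGain}
  |\nabla f|\lesssim\eta^{2\delta-1-k}\qquad\text{provided }2\delta<k+1.
\end{equation}
Thus $\delta$ can be doubled in \eqref{EqHdelta} as long as $2\delta<1$. It follows that \eqref{EqHdelta} holds for all $\delta<1$.

\textit{Step (2): two derivatives.} By H\"older's inequality, whether a function of $(x',\eta)$ lies in $L:=\bigcap_{p<\infty}L^p_{\mathrm{loc}}(\R^2\times\R^{2+2k})$ does not depend on $k$. Step (1) gives $\Delta u\in L$, hence $\nabla^2u\in L$. In particular $\nabla u$ is bounded and $\eta^{-1}\pa_\eta u\in L$. Next, \eqref{EqGain} with $k=1,2$ and $\delta$ close to $1$ shows that $v$ is bounded, and that $\nabla v$, $\bar v$, $\eta\vartheta$ and $\eta\tau$ are $\cO(\eta^{-\eps})$ for every $\eps>0$. Hence $\dv\vartheta\in L$ and $\Delta_1v\in L$. This gives $\nabla^2v\in L$ and $\eta^{-1}\pa_\eta v\in L$. The last equation now reads
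\[
  \Delta_2\bar v-\nabla(2a+4\tilde b)\cdot\nabla\bar v\in L.
\]
The drift is bounded and $\bar v\in H^1_{\mathrm{loc}}(\R^2\times\R^6)$, so $\nabla^2\bar v\in L$. All unknowns therefore lie in $C^{1,1/2}$.

\textit{Step (3): all derivatives.} For a function of $(x',\eta)$, membership in $C^{j,1/2}$ is also independent of $k$: it is equivalent to that of the even extension in $\eta$. The formula $\eta^{-1}\pa_\eta f=\int_0^1(\pa_\eta^2f)(x',t\eta)\,dt$ shows that $\eta^{-1}\pa_\eta$ maps $C^{j+1,1/2}$ to $C^{j-1,1/2}$. Note also that $\eta^2\vartheta\cdot\vartheta$, $\eta^2\tau\cdot\vartheta$ and $\eta^2|\tau|^2$ are polynomials in $x''$, the unknowns and their first derivatives.

Suppose that all unknowns lie in $C^{j,1/2}$, $j\geq1$. Then $\Delta u\in C^{j-1,1/2}$, so $u\in C^{j+1,1/2}$ by Schauder theory. This gives $\Delta_1v\in C^{j-1,1/2}$, so $v\in C^{j+1,1/2}$. This in turn gives $\Delta_2\bar v\in C^{j-1,1/2}$, so $\bar v\in C^{j+1,1/2}$. The constants in each of these estimates depend only on $K$ and $j$.
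\end{proof}

\subsection{Existence and asymptotics}
\label{SubsecExistence}

Let $\dist$ denote the distance in the space of positive definite matrices with the metric $\tr((G^{-1}dG)^2)$. This space is a Hadamard manifold.

\begin{prop}
\label{PropExistence}
There is a smooth axisymmetric harmonic map $\Phi\colon\R^3\setminus\Gamma\to\cU$ with $\inf q>0$ and
\begin{equation}
\label{EqApriori}
  \dist(G,G_0)+|\psi|+|y-y_0|_W\leq C\la r\ra^{-1/2}.
\end{equation}
\end{prop}
\begin{proof}
Let $\Omega=\Omega_j$ be the set of points with $r<j$ whose distance from $\Gamma$ exceeds $1/j$.

\textit{Step (1): the Dirichlet problem.} Let $m=\max_{\ol\Omega}\cC(\Phi_0)$. We minimize the energy among axisymmetric maps into the compact set $\{\cC\leq m+1\}\subset\cU$ whose coordinates differ from those of $\Phi_0$ by elements of $H^1_0(\Omega)$. The direct method gives a minimizer $\Phi$.

Let $f(t)=(t-m)_+^4$. The forward flow of $-\nabla f(\cC)$ preserves the class of competitors. Differentiating the energy along this flow and using the convexity of $\cC$, we find
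\[
  0\leq-\int_\Omega\mathrm{Hess}\bigl(f(\cC)\bigr)(\nabla\Phi,\nabla\Phi)\leq-\int_\Omega f''(\cC(\Phi))\,|\nabla(\cC(\Phi))|^2.
\]
So $(\cC(\Phi)-m)_+\in H_0^1(\Omega)$ has vanishing gradient, and $\cC(\Phi)\leq m$. The constraint is therefore inactive. Thus $\Phi$ is critical with respect to bounded axisymmetric variations, and by averaging over rotations, with respect to all bounded variations. It is weakly harmonic, and hence smooth in $\Omega$ by Corollary~\ref{CorInterior}.

\textit{Step (2): bounds independent of $j$.} We apply the weak maximum principle to functions in $H^1_0(\Omega)$. By \eqref{EqHs}, we have $s\geq s_0$. The logarithms of the diagonal entries of $W$ are subharmonic by Proposition~\ref{PropConvex}, and those of $W_0$ are harmonic. So each diagonal entry of $W$ is bounded by that of $W_0$. In particular,
\begin{equation}
\label{EqLower}
  W\leq3W_0,\qquad\mu_iG^{ii}\leq e^{2(s-s_0)},\quad i=1,2.
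\end{equation}
Put $Y=|y-y_0|_W$. By \eqref{EqModel}, \eqref{EqY} and \eqref{EqLower},
\begin{equation}
\label{EqY2}
  \Delta Y^2\geq|E|^2+|T|^2-C\la r\ra^{-4}-CY\la r\ra^{-3}.
\end{equation}
The Newtonian potential of $\la r\ra^{-3}$ is $\cO(\la r\ra^{-1/2})$, so $Y^2\leq C(1+\sup Y)\la r\ra^{-1/2}$. This bounds $\sup Y$, and shows that the error terms in \eqref{EqY2} are $\cO(\la r\ra^{-13/4})$. Adding \eqref{EqLog} and using \eqref{EqHs}, we get
\[
  \Delta\bigl(2(s-s_0)-\log q+Y^2\bigr)\geq-C\la r\ra^{-13/4},
\]
and therefore
\[
  2(s-s_0)-\log q+Y^2\leq C\la r\ra^{-1}.
\]
All three summands are non-negative. This gives the bounds for $q$, $|\psi|$ and $Y$. By \eqref{EqLower}, the matrix $G_0^{1/2}G^{-1}G_0^{1/2}$ has trace at most $2e^{C/\la r\ra}$ and determinant at least $e^{-C/\la r\ra}$. The logarithms of its eigenvalues are thus $\cO(\la r\ra^{-1/2})$, which proves \eqref{EqApriori} on $\Omega_j$.

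\textit{Step (3): the limit.} By Step (2) and Corollary~\ref{CorInterior}, a subsequence of the maps converges in $C^\infty_{\mathrm{loc}}(\R^3\setminus\Gamma)$ as $j\to\infty$.
\end{proof}

To describe the behavior at infinity, we use the harmonic maps
\[
  \Phi_\lambda=(\lambda^{-1}G,\ \lambda^{-1/2}\psi,\ \lambda^{-1}\chi,\ \lambda^{-3/2}\zeta)(\lambda\,\cdot),\qquad\lambda\gg1,
\]
on the shell $\{\frac12\leq r\leq2\}$. They arise from $\Phi$ by a dilation and an isometry of $\cT$ which preserves $q$. We compare $\Phi_\lambda$ with the Schwarzschild--Tangherlini map with parameter $\ell/\lambda$. Near the axes, the $C^j$ distance between the two is measured using the functions $a,\tilde b,v_n$ of Definition~\ref{DefRegular}. We can now state the full version of Theorem~\ref{ThmHodge}.

\begin{thm}
\label{ThmSummary}
For all $\ell>0$ and $\mathbf c\in\R^3$, there is an axisymmetric harmonic map $\Phi\colon\R^3\setminus\Gamma\to\cU$ with $\inf q>0$ which is regular at $\Gamma_1$ and $\Gamma_2$, with $y=0$ on $\Gamma_1$ and $y=\mathbf c$ on $\Gamma_2$. For all $j$ and $\eps>0$, the $C^j$ distance between $\Phi_\lambda$ and the Schwarzschild--Tangherlini map on the shell is $\cO(\lambda^{-1+\eps})$.
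\end{thm}
\begin{proof}
Take $\Phi$ from Proposition~\ref{PropExistence}. Near a point of $\Gamma_1$, the matrix $G$ is comparable to $\diag(\eta^2,1)$, so $a$, $\tilde b$ and $w/\eta$ are bounded. The bounds on $|\psi|$ and on $|y|_W^2=e^{-2s}(\chi^2+|\sigma|^2)$ give the rest of \eqref{EqK}. Regularity follows from Proposition~\ref{PropSmooth}, because smooth functions on $\R^4$ which depend only on $(\xi,\eta)$ are smooth in $(\xi^2,\eta^2)$. The axis $\Gamma_2$ is treated in the same way.

The same argument gives \eqref{EqK} for $\Phi_\lambda$ near the shell, uniformly in $\lambda$. So $\Phi_\lambda$ is bounded there in every $C^j$. Suppose that the left side of \eqref{EqApriori} is $\cO(r^{-\gamma})$, where $0<\gamma\leq1$. The rescaled function $y_0$ is $\cO(\lambda^{-1})$. By interpolation, the differences of $a$, $\tilde b$ and the coordinates $n$ from their Schwarzschild--Tangherlini values are then $\cO(\lambda^{-\gamma+\eps})$ in every $C^j$. Division by $\eta^{2k_n}$ costs finitely many derivatives, so the same holds for the $v_n$.

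It remains to show that any $\gamma<1$ is allowed. The case $\gamma=\frac12$ gives $\fm=\cO(r^{-3+\eps})$, uniformly up to the axes. By \eqref{EqHpsi}, \eqref{EqKato} and \eqref{EqRG}, we have $\Delta|\psi|\geq-C\fm$. On the support of $\nabla y_0$, the operator $W^{-1}\nabla W$ has $W$-norm $\cO(r^{-1})$, so \eqref{EqModel} and \eqref{EqKato} give $\Delta|y-y_0|_W\geq-Cr^{-3}$. For two maps into a Hadamard manifold, the Laplacian of their distance is bounded from below by minus the sum of the norms of their tension fields \cite{W3}. By \eqref{EqHG}, this gives $\Delta\dist(G,G_0)\geq-C\fm$. These three functions are bounded and tend to $0$ at infinity, and $\Gamma$ is polar. Comparison with a multiple of $r^{-1+\eps}$ finishes the proof.
\end{proof}

\section{Results for the Einstein--Maxwell equations}
\label{SecSpacetime}

Let $\Phi$ be the map of Theorem~\ref{ThmSummary} with $\mathbf c=\frac4\pi(Q,J_1,J_2)$. Lemma~\ref{LemmaReduction} gives a solution of \eqref{EqEM} on $M\cap\{x_1x_2\neq0\}$. We have to extend it to the axes and to the horizon.

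\subsection{The remaining metric functions}

We work in the chart $(\xi,\eta)$, which covers $\ol\Pi\setminus\Gamma_2$; the other chart is handled in the same way. Define $Z$ and $\beta$ by
\[
  e^{2\nu}(d\rho^2+dz^2)=\eta^2e^{2Z}(d\xi^2+d\eta^2),\qquad\beta=a+2\tilde b.
\]

\begin{lemma}
\label{LemmaQuadratures}
The functions $V,\omega^i,Z$ are smooth in $(\xi^2,\eta^2)$ and constant on the horizon. The function $Z-\beta$ is constant on $\Gamma_1$.
\end{lemma}
\begin{proof}
The components of $W\,dy$ are linear combinations of $j_\chi,j_{\sigma_1},j_{\sigma_2}$, with coefficients which are polynomials in $w$ and $\psi$. By \eqref{EqForms}, each has the form $f_1\,\xi\,d\xi+f_2\,d\eta/\eta$, with $f_1,f_2$ smooth in $(\xi^2,\eta^2)$. The operator $\rho\,*$ maps this form to $\pm(f_1\xi^2\,\eta\,d\eta-f_2\,\xi\,d\xi)$. This is a smooth $1$-form in the variables $(\xi^2,\eta^2)$, and its pullback to $\xi=0$ vanishes. This proves the claims about $V$ and $\omega$.

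By \eqref{EqIwasawa} and \eqref{EqForms},
\[
  \Phi^*h=2\eta^{-2}d\eta^2+2\eta^{-1}d\eta\,d\beta+\hat h,
\]
where $\hat h$ is a smooth symmetric tensor in $(\xi,\eta)$ which is invariant under both reflections. Equation \eqref{EqNu} says that $\mathrm{Hess}\,\rho+\rho\,\Phi^*h$ is pure trace, the Hessian being that of $e^{2\nu}(d\rho^2+dz^2)$. In the conformal coordinates $(\xi,\eta)$, the singular terms cancel, and this condition becomes
\begin{equation}
\label{EqZ}
\begin{split}
  (\xi\pa_\xi+\eta\pa_\eta)Z&=\xi\pa_\xi\beta+\xi\eta\,\hat h_{\xi\eta},\\
  (\xi\pa_\eta-\eta\pa_\xi)Z&=\xi\pa_\eta\beta+\tfrac12\xi\eta\,(\hat h_{\eta\eta}-\hat h_{\xi\xi}).
\end{split}
\end{equation}
The right side $f$ of the first equation is smooth in $(\xi^2,\eta^2)$ and vanishes at the origin. So $Z$ is the sum of $\int_0^1f(t\xi,t\eta)\,dt/t$, which is smooth in $(\xi^2,\eta^2)$, and of a function of the polar angle. Letting $(\xi,\eta)\to0$ in the second equation shows that the latter function is constant. The two remaining claims follow by restricting the first equation to $\xi=0$ and to $\eta=0$.
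\end{proof}

We next fix the constants of integration. The functions associated with $\Phi_\lambda$ are
\[
  V(\lambda\,\cdot),\qquad\lambda^{1/2}\omega(\lambda\,\cdot),\qquad(\nu-\nu_0)(\lambda\,\cdot).
\]
By Theorem~\ref{ThmSummary}, \eqref{EqConj} and \eqref{EqZ}, their differentials are $\cO(\lambda^{-1+\eps})$ in every $C^j$ on the shell, up to the axes. Summing over dyadic shells shows that $V$, $\omega$ and $\nu-\nu_0$ have limits at infinity, independent of the direction. We normalize these limits to be $0$. The three displayed functions are then themselves $\cO(\lambda^{-1+\eps})$ in every $C^j$.

\subsection{Proof of Theorem~\ref{ThmMain}}

With $\tilde s=a+\tilde b$, formula \eqref{EqAnsatz} reads
\begin{equation}
\label{EqLocal}
\begin{split}
  g&=e^{-2\tilde s}\bigl(-\xi^2dt^2+e^{2Z}(d\xi^2+d\eta^2)\bigr)+e^{2\tilde b}\eta^2(\varpi^1)^2+e^{2a}(\varpi^2+v_w\eta^2\varpi^1)^2,\\
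  A&=V\,dt+v_{\psi_1}\eta^2\varpi^1+\psi_2\varpi^2.
\end{split}
\end{equation}

\textit{The axes.} Recall that $x_1=\eta e^{i\phi^1}$. The tensors $\eta\,d\eta$, $\eta^2d\phi^1$ and $d\eta^2+\eta^2(d\phi^1)^2$ are smooth in $x_1$. So $A$ is smooth at $x_1=0$. The metric $g$ is smooth and Lorentzian there if and only if $Z-\tilde s=\tilde b$ at $\eta=0$, that is, $Z=\beta$ on $\Gamma_1$. This condition holds for $g_0$. By Lemma~\ref{LemmaQuadratures}, the function
\[
  Z-\beta=(\nu-\nu_0)-(\beta-\beta_0)\quad\text{on }\Gamma_1
\]
is constant. It tends to $0$ at infinity, so it vanishes. The same argument applies to $\Gamma_2$, with the same normalization of $\nu$. Hence $(g,A)$ is smooth on $M$, and it solves \eqref{EqEM} everywhere by continuity.

\textit{Infinity.} The solution associated with $\Phi_\lambda$ is $(\lambda^{-1}g,\lambda^{-1/2}A)$, written in the coordinates $\lambda^{-1/2}(t,x)$. We have shown that all functions in \eqref{EqLocal} differ on the shell from their Schwarzschild--Tangherlini values by $\cO(\lambda^{-1+\eps})$, in every $C^j$. The same follows for $(Z-\beta)/\eta^2$, and thus for the Cartesian components of $g$ and $A$. Since $|x|^2$ is comparable to $r$, this proves (1).

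\textit{The horizon.} Let $Z_H,V_H,\omega_H^i$ be the constant values on the horizon, and put $\kappa=e^{-Z_H}$. Note that $Z=\nu$ there, so the two charts give the same constant. Replace $\phi^i$ by $\phi^i+\omega_H^it$, and $A$ by $A-V_H\,dt$. With $\alpha$ as in \eqref{EqAlpha}, the new $\omega^i$ and $V$ are smooth multiples of $\alpha^2$ on $\ol X$, and $\xi^2=\mu_2\alpha^2$. It follows from \eqref{EqLocal} that, near $\pa\ol X$,
\[
  g=H\,(d\alpha^2-\kappa^2\alpha^2dt^2)+g'.
\]
Here $H>0$ is smooth on $\ol X$. The tensors $g'$ and $A$ are built from $\alpha^2dt$ and smooth tensors on $\ol X$, and $g'$ induces a Riemannian metric on $\pa\ol X$.

In the coordinates $x^\pm=\alpha e^{\pm\kappa t}$, we have
\[
  \alpha^2=x^+x^-,\quad2\kappa\alpha^2dt=x^-dx^+-x^+dx^-,\quad d\alpha^2-\kappa^2\alpha^2dt^2=dx^+dx^-.
\]
After extending the coefficients smoothly and invariantly across $\pa\ol X$, we obtain a smooth Lorentzian metric and a smooth Maxwell field near $\{x^+x^-=0\}$. In the new coordinates, $\pa_t=\kappa(x^+\pa_{x^+}-x^-\pa_{x^-})$. So $\{x^+x^-=0\}$ is a bifurcate Killing horizon with surface gravity $\kappa$ and bifurcation surface $\pa\ol X\cong\mathbb S^3$. Its area is
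\[
  \mathcal A=4\pi^2\int_{-\ell}^\ell e^\nu\,dz=8\pi^2\ell/\kappa.
\]

Along a causal curve, $\rho^{-2}e^{2\nu}(d\rho^2+dz^2)\leq dt^2$. The metric on the left equals $\xi^{-2}e^{2Z}(d\xi^2+d\eta^2)$, and it places the horizon at infinite distance. By (1), it does the same for infinity. A causal curve therefore stays in a compact subset of $X$ while $t$ is bounded. As $dt$ is timelike, its level sets are Cauchy hypersurfaces. This proves (2).

\textit{The charges.} By \eqref{EqConj2}, for a suitable orientation, the pullbacks of $\star F$ and $\star\,d(\pa_{\phi^i}^\flat)$ to a level set of $t$ are $d\chi\wedge d\phi^1\wedge d\phi^2$ and $\Theta_i\wedge d\phi^1\wedge d\phi^2$. Their integrals over $|x|=R$ are $4\pi^2$ times the integrals of $d\chi$ and $d\zeta_i-\psi_i\,d\chi$ along an arc from $\Gamma_1$ to $\Gamma_2$. By Theorem~\ref{ThmSummary} with $\lambda=R^2/2$, the contribution of $\psi_i\,d\chi$ is $\cO(\lambda^{3/2}\lambda^{-2+2\eps})$, which tends to $0$. The charges are therefore $\frac\pi4\mathbf c=(Q,J_1,J_2)$, which is (3).

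Finally, (4) follows from $|\psi|^2<3$ and the Cauchy--Schwarz inequality. \qed

\end{document}
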